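\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=3.2cm]{geometry}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\JW}{\mathrm{JW}}
\newcommand{\DC}{\mathcal{DC}}
\newcommand{\SC}{\mathcal{SC}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\uw}{\underline{w}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\mt}{\emptyset}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\numberwithin{equation}{section}

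\title{Diagrammatics for singular Soergel categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We present the 2-category of singular Soergel bimodules by generators and relations, for every Coxeter system and every Frobenius realization. To the relations of a cube of Frobenius extensions one adds a Jones--Wenzl relation in rank two, and one explicit relation for each finite parabolic subgroup of higher rank. The higher relations can be replaced by known one- and two-color relations, unless type $B_3$ occurs and $2$ is not invertible. For $Sp_{2n}$ over $\Z$, $n\ge3$, they cannot.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Soergel~\cite{So} attached to a Coxeter group a monoidal category of bimodules over a polynomial ring $R$, whose Grothendieck ring is the Hecke algebra. For the symmetric group, Elias and Khovanov~\cite{EK} proved that this category has a presentation by planar diagrams. Their theorem was extended to dihedral groups in~\cite{E1} and to arbitrary Coxeter groups in~\cite{EW,EW2}; see also~\cite{Ab1,Ha}. One relation of~\cite{EW}, the Zamolodchikov relation in type $H_3$, was made explicit only recently, by Nechitailo~\cite{Ne} and Sandvik~\cite{Sa}.

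Soergel bimodules are the endomorphisms of a single object in Williamson's 2-category of \emph{singular} Soergel bimodules~\cite{Wi,Ab2}. Its objects are the invariant rings $R^I$ of the finite parabolic subgroups $W_I$. Finding a presentation of this 2-category has remained an open problem, discussed in \cite[\S1.1]{EKLP2} and \cite[\S1.3]{ET}. Elias, Snyder and Williamson~\cite{ESW} gave generators and a list of relations, which is known to be incomplete. Elias, Ko, Libedinsky and Patimo~\cite{EKLP2} built from these generators a basis of the bimodule maps. Complete presentations were known in dihedral type~\cite{E1}, universal type~\cite{ELi} and type $\tilde A_2$~\cite{E2}. In finite type $A$ over $\mathbb Q$ there is also a description by foams, obtained from \cite{QR,We}; see \cite[Appendix A]{HRW}. A partial presentation in finite and affine type $A$ appears in~\cite{ELo}.

We solve the problem for all Coxeter systems. We assume that the rings $R^I$ form Frobenius extensions, since this is what defines the generators. The base may be any domain. The realization need not be balanced, and $W$ need not act faithfully. Our 2-category $\DC$ has the generators of~\cite{ESW}, namely boxes, cups, caps and crossings, and three kinds of relations:
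\begin{itemize}
\item a subset of the Frobenius relations of~\cite{ESW};
\item the Jones--Wenzl relation of~\cite{E1}, for each finite $W_I$ of rank two;
\item a \emph{twist relation} for each finite $W_I$ of rank at least three, given by the same two-term formula in all types.
\end{itemize}
The main result (Theorem~\ref{main} in Section~\ref{sec-conseq}) is that the evaluation 2-functor from $\DC$ to singular Bott--Samelson bimodules is bijective on 2-morphisms. The category presented in~\cite{EK} is the case of the symmetric group, restricted to regular Bott--Samelson bimodules. No Zamolodchikov relation is imposed. All of them, including the one in type $H_3$, are consequences.

One would like to need no new relation at all, so that~\cite{ESW} and the Jones--Wenzl relations already give the presentation. Theorem~\ref{second} proves this whenever $2$ is invertible or $W$ has no parabolic subgroup of type $B_3$. This covers every Coxeter group over a field of characteristic zero, and finite and affine type $A$ over $\Z$. The same theorem shows that the statement is false for $Sp_{2n}$ over $\Z$ when $n\geq 3$.

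The proof does not simplify diagrams, and does not use the spanning theorem of~\cite{EW}. We construct a left inverse of the evaluation functor by induction on the Bruhat order. An induction of a similar spirit was used by Tao and Travkin~\cite{TT} to express the affine Hecke category as a colimit. The facts about bimodules in Section~\ref{subsec-bimod} are versions of the light leaves theorems of Libedinsky~\cite{Li}, Abe~\cite{Ab1} and \cite{EKLP2}. We include proofs because we need them in our generality.

\section{Preliminaries}

Fix a commutative domain $\Bbbk$ and a Coxeter system $(W,S)$ with $S$ finite. A subset $I\subset S$ is \emph{finitary} if $W_I$ is finite, and then $w_I$ is its longest element. The letters $I,J,K,L$ denote finitary subsets. We write $s$ for $\{s\}$, and $Js$ for $J\cup\{s\}$ when $s\notin J$. The minimal element of $p\in W/W_I$ is $p_-$. Cosets are ordered by the Bruhat order on their minimal elements, or equivalently on their maximal elements.

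\subsection{Realizations}

A realization is a free $\Bbbk$-module $V$ of finite rank, with nonzero $\alpha_s\in V$ and $\alpha_s^\vee\in V^*$, such that $\alpha_s^\vee(\alpha_s)=2$ and $s(v)=v-\alpha_s^\vee(v)\alpha_s$ defines an action of $W$. As in~\cite{Ha}, we require that for $m=m_{st}<\infty$ the two-colored quantum binomial coefficients $\genfrac{[}{]}{0pt}{}{m}{j}$ of both colors vanish for $0<j<m$. By \cite[Theorem B]{Ha} the two-colored Jones--Wenzl projectors on $m-1$ strands then exist over $\Bbbk$. This requirement is already needed to define the category of~\cite{EW}.

Let $R=\operatorname{Sym}V$ with $\deg V=2$. Let $Q$ be its fraction field, $R^I=R^{W_I}$, and $\pa_s f=(f-sf)/\alpha_s$.

\begin{defn}
The realization is \emph{Frobenius} if each finite $W_I$ acts faithfully, and we are given homogeneous $R^I$-linear maps $\pa^J_I\colon R^J\to R^I$ for $J\subset I$ with the following properties.
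\begin{enumerate}
\item There are finitely many homogeneous $a_i,b_i\in R^J$, called \emph{dual families}, with $f=\sum\pa^J_I(fa_i)b_i=\sum a_i\pa^J_I(b_if)$ for all $f\in R^J$.
\item $\pa^K_I\pa^J_K=\pa^J_I$ for $J\subset K\subset I$, and $\pa^\mt_s=\pa_s$.
\item For each reduced word $\uw=s_1\dots s_d$ of $w_I$ we have $\pa_{s_1}\cdots\pa_{s_d}=u_{\uw}\,\pa^\mt_I$ for some $u_{\uw}\in\Bbbk^\times$.
\end{enumerate}
\end{defn}

We fix a Frobenius realization from now on, and we drop a superscript $\mt$. Examples come from Demazure's theorem; see \cite{De} and \cite[\S4]{EKLP1}. They include the real geometric representation of any $W$, the permutation representations of finite and affine type $A$ over $\Z$, and the weight lattice of $Sp_{2n}$ over $\Z$. The units $u_{\uw}$ allow for unbalanced examples, such as the $q$-deformed permutation representation of affine type $A$ over $\Z[q^{\pm1}]$. The hypothesis does exclude the torsion primes of finite parabolic subgroups.

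By (1), $R^J$ is projective over $R^I$. The degree zero part of $1=\sum \pa^J_I(a_i)b_i$ shows that $\pa^J_I$ is onto. Choose $\varpi_s\in V$ with $\pa_s\varpi_s=1$. Then $\{1,\varpi_s\}$ is a basis of $R$ over $R^s$.

The element $\sum a_i\otimes b_i\in R^J\otimes_{R^I}R^J$ is independent of choices and commutes with $R^J$. Put $\mu^J_I=\sum a_ib_i$, so that $\mu_I=\mu_J\mu^J_I$. The trace of multiplication by $f$ on $R^J$ over $R^I$ is $\pa^J_I(\mu^J_If)$. Galois theory now gives
\begin{equation}\label{galois}
\pa^J_I(f)=\sum_{y\in W_I/W_J}y(f/\mu^J_I),\qquad \sum_i y(a_i)b_i=0\quad (y\in W_I\smallsetminus W_J).
\end{equation}
A \emph{root} of a reflection $r$ is a generator of $(1-r)V$, and is unique up to a unit. Comparing coefficients of $w_I$ in (3) shows that $\mu_I$ is a unit times the product of the roots of the reflections in $W_I$.

\subsection{Singular Soergel bimodules}

A \emph{word} is a sequence $Z=[I_0,\dots,I_n]$ in which consecutive entries differ by one element. Words are concatenated from left to right, sharing their common entry. To an \emph{ascending} step $[J,Js]$ or a \emph{descending} step $[Js,J]$ we attach the ring $R^J$, viewed as a bimodule. The tensor product of the steps is the singular Bott--Samelson bimodule $\F(Z)$, an $(R^{I_0},R^{I_n})$-bimodule. It contains the element $1^\otimes=1\otimes\dots\otimes1$. We put $B_s=[\mt,s,\mt]$, and call a product $B_{\uw}=B_{s_1}\cdots B_{s_d}$ a \emph{thin} word of length $d$.

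When $W$ is not faithful there are too many bimodule maps, and we follow Abe~\cite{Ab1,Ab2}. An object of $\A^I$ is an $(R,R^I)$-bimodule $X$, finitely generated and projective on the left, together with a decomposition
\[ Q\otimes_RX=\bigoplus_{p\in W/W_I}X_p \]
such that $f\in R^I$ acts on the right of $X_p$ by the scalar $p_-(f)$. Morphisms are the bimodule maps that preserve the decompositions. The \emph{support} of $X$ is the set of $p$ with $X_p\ne0$. The object $T_p$ is $R$ with this twisted right action, supported at $p$. We write $R$ for $T_e\in\A^\mt$.

For $J\subset I$, restriction $\A^J\to\A^I$ adds up the components $X_q$ with $q\subset p$. Induction $\A^I\to\A^J$ is $-\otimes_{R^I}R^J$. By Galois theory it replaces $X_p$ by one copy of $X_p$ for each $q\subset p$. Thus words act on these categories from the right.

In particular $Q\otimes_{R^{I_0}}\F(Z)$ is a sum of lines indexed by \emph{paths} $p_0,\dots,p_n$. Here $p_0=W_{I_0}$, $p_j\in W/W_{I_j}$, and consecutive cosets are nested. A bimodule map $\F(Z)\to\F(Z')$ is \emph{admissible} if it preserves the decomposition according to the last coset of the path. Such a map induces a morphism $XZ\to XZ'$ in $\A^{I_n}$ for every $X\in \A^{I_0}$, because the components of $X_pZ$ are indexed by the same paths, translated by $p_-$.

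\begin{defn}
The 2-category $\SC$ has the finitary subsets as objects, the words as 1-morphisms, and the admissible maps as 2-morphisms.
\end{defn}

If $W$ acts faithfully on $V$, then distinct cosets $p$ give distinct homomorphisms $R^I\to Q$, and every bimodule map is admissible. Singular Soergel bimodules are obtained from $\SC$ by allowing grading shifts, direct sums and summands. The grading plays no part in our arguments, and we allow inhomogeneous maps.

\subsection{Methodology}

Fullness of the evaluation functor will come from a light leaves argument. For faithfulness we fix the leftmost label to be $\mt$, and build a functor $G$ from bimodules back to diagrams, adding one element of $W$ at a time. We make $G$ commute with restriction. It then commutes with induction up to a direct summand, and the relations are used to show that this summand is zero.

\section{Definition of $\DC$}

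The objects and 1-morphisms of $\DC$ are those of $\SC$. We use the diagrams of~\cite{ESW}: regions are labelled by finitary subsets, and a strand of color $s$ separates $J$ from $Js$. All relations below are written as formulas.

\subsection{Zero colors and one color}

There is a \emph{box} $f\colon[I]\to[I]$ for each $f\in R^I$, which $\F$ sends to multiplication by $f$. For $I=Js$ there are four cups and caps, listed here with their images.
\[
\begin{array}{ll@{\qquad}ll}
\eta\colon[I]\to[I,J,I], & f\mapsto f, & \eps\colon[J,I,J]\to[J], & f\otimes g\mapsto fg,\\[2pt]
\delta\colon[J]\to[J,I,J], & 1\mapsto\sum a_i\otimes b_i, & \tau\colon[I,J,I]\to[I], & f\mapsto\pa^J_If.
\end{array}
\]
We impose the following relations.
\begin{itemize}
\item[(D1)] Boxes define a $\Bbbk$-algebra map $R^I\to\End([I])$. A box $f\in R^{Js}$ slides across any strand separating $Js$ from $J$.
\item[(D2)] The pairs $(\eta,\eps)$ and $(\delta,\tau)$ satisfy the zigzag identities.
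\item[(D3)] With the boxes $f,a_i,b_i$ placed in the middle region of $[I,J,I]$,
\[ \tau\circ f\circ\eta=\pa^J_I(f),\qquad 1_{[I,J,I]}=\textstyle\sum_i a_i\circ\eta\circ\tau\circ b_i. \]
\item[(D4)] For $J=\mt$ and $I=s$, we have $\eps\circ\delta=\alpha_s$.
\end{itemize}

\subsection{Crossings}

For $Jst$ finitary there is a \emph{crossing} $[J,Js,Jst]\to[J,Jt,Jst]$, which $\F$ sends to the identity of $R^J$.
\begin{itemize}
\item[(D5)] These crossings satisfy the Reidemeister II and III relations. The mate of a crossing with respect to $(\eta,\eps)$ equals its mate with respect to $(\delta,\tau)$.
\end{itemize}
By the Coxeter presentation of the symmetric group, crossings identify all ascending words from $J$ to $I$ canonically. Their mates identify the descending words. These identifications respect concatenation and, by the last part of (D5), both adjunctions.

We suppress the identifications, and write $[J,I]$ and $[I,J]$ for any $J\subset I$. Nested cups and caps define $\eta,\eps,\delta,\tau$ for all $J\subset I$. They satisfy (D1)--(D3), since dual families multiply in towers.

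Let $Z=[I_0,\dots,I_n]$ be a word whose entries all lie in $I$. A descending step satisfies $[I_j,I_{j+1}][I_{j+1},I]=[I_j,I_{j+1},I_j][I_j,I]$. So one cup $\eta$, or one cap $\tau$, for each descending step defines
\[ \eta_Z\colon[I_0,I]\to Z[I_n,I],\qquad \tau_Z\colon Z[I_n,I]\to[I_0,I]. \]
Bending the last strands gives
\[ \iota_Z=(Z\eps)\circ(\eta_Z[I,I_n])\colon[I_0,I,I_n]\to Z,\qquad \pi_Z=(\tau_Z[I,I_n])\circ(Z\delta)\colon Z\to[I_0,I,I_n]. \]
Let $\pa_Z\colon R^{I_n}\to R^{I_0}$ be the composite of the traces along descending steps and the inclusions along ascending steps. Then $\F(\iota_Z)(1\otimes1)=1^\otimes$ and $\F(\pi_Z)(1^\otimes)=\sum\pa_Z(a_i)\otimes b_i$. Consequently
\begin{equation}\label{split}
\text{if }\pa_Z=u\,\pa^{I_n}_I,\text{ then }\F(\pi_Z)(1^\otimes)=u\,(1\otimes1)\text{ and }\F(\pi_Z\iota_Z)=u.
\end{equation}
This applies to $Z=B_{\uw}$, with $u=u_{\uw}$, when $\uw$ is a reduced word for $w_I$.

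\subsection{The dihedral relation}

Let $I=\{s,t\}$ and $m=m_{st}<\infty$. Let $Z=[s,\mt,t,\mt,s,\dots]$ be the alternating word that begins and ends with a singleton and contains $m$ singletons. Then \eqref{split} applies with $u=u_{sts\dots}$.

Regard $[s,\mt,t]$ and $[t,\mt,s]$ as two-colored Temperley--Lieb strands. The cap is $\tau\eps\colon[s,\mt,t,\mt,s]\to[s]$ and the cup is $\delta\eta$. A circle evaluates to $\pa_s\alpha_t$. Let $\JW\in\End(Z)$ be the Jones--Wenzl projector on $m-1$ strands. It is a combination of crossingless matchings, the identity has coefficient $1$, and all caps kill it. For each ordered pair $(s,t)$ we impose
\begin{itemize}
\item[(D6)] $\iota_Z\circ\pi_Z=u\,\JW$.
\end{itemize}

\subsection{The twist relation}

Let $z_s\in\End(B_s)$ be the box $\varpi_s$ in the left region minus the box $\varpi_s$ in the right region. Its image under $\F$ factors through the twisted bimodule $T_s$. For each finitary $I$ with $|I|\ge3$, choose one reduced word $\uw=s_1\dots s_d$ for $w_I$. Let $z_{\uw}\in\End(B_{\uw})$ be the horizontal product of $z_{s_1},\dots,z_{s_d}$. We impose
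\begin{itemize}
\item[(D7)] $z_{\uw}\circ\iota_{B_{\uw}}\circ\pi_{B_{\uw}}=u_{\uw}\,z_{\uw}$.
\end{itemize}

\subsection{The complete definition and the functor $\F$}

\begin{defn}
$\DC$ is the $\Bbbk$-linear 2-category generated by the boxes, cups, caps and crossings, subject to (D1)--(D7).
\end{defn}

Give each generator the degree of its image under $\F$. Then all the relations are homogeneous.

\begin{prop}\label{functor}
The assignments above define a 2-functor $\F\colon\DC\to\SC$.
\end{prop}

The proof is postponed to Section~\ref{subsec-functor}.

\section{Consequences}\label{sec-conseq}

\subsection{Terminology}

A \emph{calculus} is a 2-category with the generators of $\DC$, whose relations include (D1)--(D6) and are all respected by $\F$. Fix a calculus. Let $\M^I$ be the closure under direct sums and retracts of its category of words from $\mt$ to $I$. Let $\HH^I\subset\A^I$ be the corresponding category of bimodules. Both are $R$-linear, through boxes in the leftmost region.

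For $J\subset I$ we write $\Res^J_IX=X[J,I]$ and $\Ind^J_IN=N[I,J]$, and we omit indices that are clear. These functors are biadjoint. For $X$ in $\M^J$ or $\HH^J$, an element $f\in R^J$ denotes the natural endomorphism of $X$ given by a box in the \emph{rightmost} region. Relation (D3) reads
\begin{equation}\label{frames}
\tau\Res(f)\,\eta=\pa^J_I(f),\qquad \textstyle\sum_i\Res(a_i)\,\eta\,\tau\Res(b_i)=1_{\Res\Ind N}.
\end{equation}
So $N$ is a retract of $\Res\Ind N$, and $\Res\Ind N$ is a retract of a sum of copies of $N$, naturally in $N$. The maps $\Res(f)\eta$ are jointly epic, and the maps $\tau\Res(f)$ are jointly monic. These properties are preserved by additive functors.

An object of $\M^\mt$ is \emph{induced from $J$} if it is isomorphic to some $\Ind_JN$. By adjunction, $\Res_J$ is faithful on morphisms out of such an object.

\subsection{Morphisms between bimodules}\label{subsec-bimod}

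In this subsection we identify words with their bimodules. For a reduced word $\uw$ of $x$, define $\pr_{\uw}\colon B_{\uw}\to T_x$ by
\[ f_0\otimes\dots\otimes f_d\mapsto f_0\cdot s_1(f_1)\cdots (s_1\cdots s_d)(f_d). \]
The support of $B_{\uw}$ is $\{y\le x\}$, and its component at $x$ is a line. Hence a morphism $B_{\uw}\to T_x$ is determined by its value on $1^\otimes$.

For the two sides $\uw,\uw'$ of a braid relation, $u_{\uw}^{-1}\iota_{B_{\uw'}}\pi_{B_{\uw}}$ preserves $1^\otimes$ by \eqref{split}. So any two reduced words of $x$ are joined by a \emph{braid map} $\rho\colon B_{\uw}\to B_{\uw'}$, which lies in the image of $\F$ and satisfies $\pr_{\uw'}\rho=\pr_{\uw}$.

Choose a reduced word for each $x$, and write $B_x$ and $\pr_x$. For $p\in W/W_I$ put $B_p=\Res_IB_{p_-}$ and $\pr_p=\Res_I\pr_{p_-}\colon B_p\to T_p$. The support of $B_p$ is $\{q\le p\}$, and its component at $p$ is a line. Let
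\[ E_p(X)=\Hom(X,T_p),\qquad E'_p(X)=\Hom(T_p,X). \]

\begin{lemma}\label{leaves}
Let $X\in\HH^I$ and $p\in W/W_I$.
\begin{enumerate}
\item[(a)] $\pr_p\circ-\colon\Hom(X,B_p)\to E_p(X)$ is onto, and $E_p(X)$ is a finitely generated projective $R$-module. If $I=\mt$ and $X$ is a word, preimages can be chosen in the image of $\F$.
\item[(b)] An element of the kernel factors through a sum of objects $B_q$ with $\ell(q_-)<\ell(p_-)$.
\item[(c)] $X$ is a retract of a sum of objects $B_q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every word from $\mt$ to $I$ is a retract of $\Res_I$ of a thin word, through maps in the image of $\F$. Indeed, each entry $[I_j]$ is a retract of $[I_j,\mt,I_j]$. Inserting these gives a product of words $[\mt,K,\mt]$ followed by $[\mt,I]$, and $[\mt,K,\mt]$ is a retract of $B_{w_K}$ by \eqref{split}.

(a) By adjunction we may assume $I=\mt$, and then that $X$ is thin. Write $p=x$. Braid maps allow us to change the reduced word of $x$. We induct on the length of $X$, the case $X=R$ being clear. For $X=X'B_s$, adjunction turns the problem into that of lifting a map $X'\to T_xB_s$ to $B_xB_s$.

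If $xs>x$, use the exact sequence
\begin{equation}\label{ses}
0\to T_x\xrightarrow{\ \delta\ }T_xB_s\to T_{xs}\to0,
\end{equation}
and take $B_{xs}=B_xB_s$. First lift the composite $X'\to T_{xs}$ to $B_xB_s$. The error lands in $T_x$; lift it to $B_x$ and compose with $\delta$. This also shows that $\Hom(X',-)$ keeps \eqref{ses} exact, so $E_x(X)$ is free of finite rank.

If $y=xs<x$, take $B_x=B_yB_s$. Then $T_xB_s=T_yB_s$. Under this identification, $\pr_xB_s$ composed with the map $B_yB_s\to B_yB_sB_s$ given by $\eta$ is $\pr_yB_s$. So the previous case applies.

Next we show that a map $\phi\colon X\to B_{\uw}$ killed by $\pr_{\uw}$ factors through a sum of thin words shorter than $\uw$. We induct on the length of the reduced word $\uw=\uw's$; for the empty word, $\phi=0$. By \eqref{ses} and (a), there is $\psi\colon X\to B_{\uw'}$ such that $\pr_{\uw'}B_s$ kills $\phi-\delta\psi$. The adjoint map $XB_s\to B_{\uw'}$ is killed by $\pr_{\uw'}$, so it factors through thin words shorter than $\uw'$. This proves the claim.

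Apply the claim to $1-\rho'\rho$, where $\rho,\rho'$ are braid maps in opposite directions. It shows that $B_{\uw}$ is a retract of the sum of $B_{\uw'}$ and shorter thin words, for any two reduced words $\uw,\uw'$ of the same element. Moreover $B_sB_s\cong B_s^{\oplus2}$, and $\Res_I(YB_s)\cong\Res_IY^{\oplus 2}$ for $s\in I$. By induction on $d$, it follows that $\Res_I$ of a thin word of length $d$ is a retract of a sum of objects $B_q$ with $\ell(q_-)\le d$. This proves (c). Together with the claim and adjunction, it proves (b).
\end{proof}

The left dual $\Hom_R(-,R)$ is a duality of $\A^I$. It fixes $T_p$ and commutes with $\Res$. It commutes with $\Ind$ because the extensions are Frobenius. So it preserves $\HH^I$ and fixes $B_p$. Dualizing $\pr_p$ gives $i_p=\Res_I i_{p_-}\colon T_p\to B_p$, which satisfies the dual of Lemma~\ref{leaves}.

Choose $R$-linear sections $\sigma\colon E_p(X)\to\Hom(X,B_p)$ and $\sigma'\colon E'_p(Y)\to\Hom(B_p,Y)$. For a lower set $\Pi\subset W/W_I$, let $\HH_\Pi\subset\HH^I$ be the full subcategory of objects supported in $\Pi$. Below, ``generate'' means under direct sums and retracts.

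\begin{prop}\label{cells}
Let $X,Y\in\HH^I$.
\begin{enumerate}
\item[(a)] The map $\bigoplus_pE'_p(Y)\otimes_RE_p(X)\to\Hom(X,Y)$, $e'\otimes e\mapsto\sigma'(e')\sigma(e)$, is bijective. Only cosets in the support of both $X$ and $Y$ contribute.
\item[(b)] The objects $B_p$ with $p\in\Pi$ generate $\HH_\Pi$. The composition map
\[ \Hom(-,Y)\otimes_{\HH_\Pi}\Hom(X,-)\to\Hom(X,Y) \]
is injective, and its image is the sum of the terms of (a) with $p\in\Pi$.
\item[(c)] Let $p$ be maximal in $\Pi$ and $\Pi'=\Pi\smallsetminus\{p\}$. Let $P\in\HH_\Pi$ have $\dim P_p=1$. Then $P$ and $\HH_{\Pi'}$ generate $\HH_\Pi$, and $\End(P)$ is the direct sum of $R\cdot1$ and the maps factoring through $\HH_{\Pi'}$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) By Lemma~\ref{leaves}(c), every morphism is a sum of composites $gh$ through objects $B_p$. Replacing $h$ by $\sigma(\pr_ph)$ and $g$ by $\sigma'(gi_p)$ changes $gh$ by composites through objects $B_q$ with $\ell(q_-)<\ell(p_-)$. Surjectivity follows by induction.

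In a nontrivial relation, take a maximal $p$ that occurs. Only the term $p$ contributes to the map $X_p\to Y_p$. There $\sigma'(e')\sigma(e)$ is a fixed nonzero multiple of $e'e$. But $E'_p(Y)\otimes_R E_p(X)$ embeds in $\Hom_Q(X_p,Y_p)$, since both factors are projective. This is a contradiction.

(b) For the first statement, apply (a) to identity maps. By (a), a map $X\to B_p$ killed by $\pr_p$ factors through objects $B_q$ with $q<p$, and dually. So the rewriting in the proof of (a) can be carried out inside the tensor product. The tensor product is therefore spanned by the tensors $\sigma'(e')\otimes\sigma(e)$ with $p\in\Pi$, and (a) gives the result.

(c) The quotient of $\End(P)$ by the maps through $\HH_{\Pi'}$ acts faithfully on $P_p$. It therefore embeds in $\End_R(E_p(P))$, which is $R$ because $E_p(P)$ is projective of rank one.

Modulo maps through $\HH_{\Pi'}$, write $1_P=\sum g_jh_j$ with $h_j\colon P\to B_p$. Then $\sum h_jg_j$ is the identity on the line $(B_p)_p$. So $1-\sum h_jg_j$ factors through $\HH_{\Pi'}$, and $B_p$ is generated by $P$ and $\HH_{\Pi'}$.
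\end{proof}

\begin{cor}\label{extend}
In the situation of Proposition~\ref{cells}(c), let $G$ be an $R$-linear functor from $\HH_{\Pi'}$ to an additive idempotent complete category, and let $\tilde P$ be an object of the target. Suppose we are given $R$-linear assignments
\[ (f\colon X\to P)\mapsto (Gf\colon GX\to\tilde P),\qquad (g\colon P\to Y)\mapsto(Gg\colon\tilde P\to GY), \]
natural in $X,Y\in\HH_{\Pi'}$, with $Gg\circ Gf=G(gf)$. Then they extend $G$ to an $R$-linear functor on $\HH_\Pi$ with $GP=\tilde P$.

A natural transformation of $R$-linear functors extends from $\HH_{\Pi'}$ to $\HH_\Pi$ once it is given a value at $P$ that commutes with all such $f$ and $g$.
\end{cor}

\begin{proof}
On $\End(P)$ put $G(r+\sum f_jg_j)=r+\sum Gf_j\circ Gg_j$. This is well defined by parts (b) and (c) of the proposition, and it respects composition by the hypotheses. Now pass to sums and retracts. The last assertion holds because $\End(P)$ is spanned over $R$ by $1$ and the composites $fg$.
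\end{proof}

\subsection{$\F$ is fully faithful}

Consider the following property of a calculus.
\begin{itemize}
\item[(V)] Let $|I|\ge3$. If $Y\in\M^\mt$ is induced from every proper subset of $I$, and $\Res_IY=0$, then $Y=0$.
\end{itemize}

\begin{prop}\label{criterion}
If a calculus satisfies \textup{(V)}, then $\F$ is injective on 2-morphisms between words that begin with $\mt$.
\end{prop}

This is the heart of the paper. It is proved in Sections~\ref{subsec-lift} and~\ref{subsec-step}.

\begin{cor}\label{bijective}
If a calculus satisfies \textup{(V)}, then $\F$ is bijective on all spaces of 2-morphisms.
\end{cor}

\begin{proof}
Let $X,Y$ be words from $I$ to $J$. Then $X$ is a retract of $[I,\mt,I]X$, and $\Hom([I,\mt,I]X,Y)\cong\Hom([\mt,I]X,[\mt,I]Y)$. Both statements are compatible with $\F$, so we may assume $I=\mt$. Injectivity is Proposition~\ref{criterion}. For surjectivity, adjunction reduces us to $Y=[\mt]$, and this is Lemma~\ref{leaves}(a) with $p=e$.
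\end{proof}

\begin{thm}\label{main}
For every Coxeter system and every Frobenius realization, the 2-functor $\F\colon\DC\to\SC$ is bijective on 2-morphisms. After adjoining grading shifts, direct sums and summands, it is an equivalence onto the 2-category of singular Soergel bimodules.
\end{thm}

\begin{proof}
We check (V). Let $Y$ be as in (V), and let $\uw$ be the word chosen in (D7). Since $Y[\mt,I,\mt]=0$, relation (D7) gives $Yz_{\uw}=0$.

For $s\in I$, write $Y=\Ind_sN$. Put $j=\Ind(\eta)\colon Y\to YB_s$ and $q=\Ind(\tau)\colon YB_s\to Y$. By \eqref{frames},
\[ q\circ Yz_s\circ j=\pa_s(\varpi_s)-\varpi_s\,\pa_s(1)=1_Y. \]
By the interchange law, $(qB_{\uw'})\circ Yz_{s\uw'}\circ(jB_{\uw'})=Yz_{\uw'}$ for any word $\uw'$ in $I$. Removing the letters of $\uw$ one at a time, we get $1_Y=0$.
\end{proof}

\begin{cor}
For words $X,Y$ from $I$ to $J$, the space $\Hom_{\DC}(X,Y)$ is a finitely generated projective left $R^I$-module. In particular, its homogeneous components are projective over $\Bbbk$.
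\end{cor}

\begin{proof}
It is a retract of $\Hom([\mt,I]X,[\mt,I]Y)$, to which Proposition~\ref{cells}(a) applies.
\end{proof}

\subsection{Removing the twist relations}

We recall two more relations from~\cite{ESW}. The first is the general form of (D4):
\begin{equation}\label{circle}
\eps\circ\delta=\mu^J_I\qquad (I=Js).
\end{equation}
The second is a Reidemeister II relation for sideways crossings. For $I=Jst$ and $Z=[Js,J,Jt]$ it reads
\begin{equation}\label{R2}
\iota_Z\circ\pi_Z=\mu_{s,t},\qquad \mu_{s,t}=\mu^{Jt}_I/\mu^J_{Js},
\end{equation}
with the box in the region $J$. Up to a unit, $\mu_{s,t}$ is the product of the roots of the reflections of $W_I$ that lie in neither $W_{Js}$ nor $W_{Jt}$. Both relations hold in $\SC$. For the second, $\F(\iota_Z\pi_Z)(h)=\sum\pa^J_{Js}(ha_i)b_i$ with dual families for $R^I\subset R^{Jt}$, and \eqref{galois} evaluates this to $\mu_{s,t}h$.

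\begin{thm}\label{second}
\textup{(a)} Suppose that $2$ is invertible in $\Bbbk$, or that $W$ has no parabolic subgroup of type $B_3$. Then \textup{(D1)--(D6)}, \eqref{circle} and \eqref{R2} are a complete set of relations for $\SC$.

\textup{(b)} For the weight lattice of $Sp_{2n}$ over $\Z$, $n\ge3$, the relations of~\cite{ESW} together with \textup{(D6)} are not complete.
\end{thm}

We need a restriction on the characteristic, which is proved in Section~\ref{subsec-torsion}.

\begin{lemma}\label{torsion}
Suppose $\Bbbk$ has a residue field of characteristic $p$. Then no subset of $S$ has any of the following types: $D_n$ $(n\ge4)$, $E_7$, $E_8$, $H_3$, $H_4$ if $p=2$; $E_6$, $E_8$, $F_4$, $H_4$ if $p=3$; $E_8$, $H_4$ if $p=5$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{second}]
(a) Let $Y$ be as in (V), and let $\mathfrak a\subset R$ be the ideal of boxes that vanish on $Y$. We must show that $1\in\mathfrak a$. For $s\in I$, the object $Y$ is induced from $s$, and the box $\pa_s(f)$ on $Y$ equals $\Ind(\tau\Res(f)\eta)$. So $\mathfrak a$ is stable under $\pa_s$. It is therefore stable under $\pa_I$, and under $s=1-\alpha_s\pa_s$.

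Let $I=Js$ and $Y=\Ind_JN$. Then $\Res^J_IN$ is a retract of $\Res_IY=0$, so \eqref{circle} gives $\mu^J_I\in\mathfrak a$. Choosing $f$ with $\pa_Jf=1$, we find
\[ [W_I:W_J]=\pa_I(f\mu^J_I)\in\mathfrak a. \]

Now let $I=Jst$ and $Y=\Ind_{Js}N$. By \eqref{R2}, the functor $\Res^J_{Jt}$ kills the endomorphism $\mu_{s,t}$ of $\Ind^J_{Js}N$. Since $\Res_J\Ind_J$ is a retract of a sum of identity functors, $\Res_{Jt}$ kills the endomorphism $\mu_{s,t}$ of $Y$. As $Y$ is induced from $Jt$, we get $\mu_{s,t}\in\mathfrak a$.

If $I$ is disconnected, take $s,t$ in different components. Then $\mu_{s,t}$ is a unit. If $I$ has type $A$, take $s,t$ to be its ends. Then $\mu_{s,t}$ is a root, so $\mathfrak a$ contains a simple root $\alpha_r$. It then contains the unit $\pa_{r'}\alpha_r$, where $r'$ is adjacent to $r$.

In the remaining types, the maximal parabolic subgroups have the following indices, among others.
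\[
\begin{array}{c|c|c|c|c|c|c|c}
B_n&D_n&E_6&E_7&E_8&F_4&H_3&H_4\\\hline
2^n&2^{n-1}&27&56,\ 576&240&24&12,\ 20&120
\end{array}
\]
Suppose that $\mathfrak a\cap\Bbbk$ lies in a maximal ideal. The residue characteristic $p$ divides the indices listed for $I$. The hypothesis excludes $B_n$ and $F_4$ with $p=2$, and Lemma~\ref{torsion} excludes every other case. So (V) holds, and Corollary~\ref{bijective} applies.

(b) Here $R=\Z[x_1,\dots,x_n]$, and the highest root is $2x_1$. Define a new evaluation as follows. A word with an entry $S$ goes to zero, as does a diagram with a region labelled $S$. Everything else goes to its image under $\F$, reduced modulo $2$.

This respects every relation that does not involve the label $S$, including (D6). It also respects every relation in which $S$ labels a boundary region. Three relations of~\cite{ESW} remain: \eqref{circle}, \eqref{R2}, and the non-oriented Reidemeister III relation. In each, one side has a region labelled $S$. The other side carries the product of the positive roots whose support contains all the colors involved. This product contains the factor $2x_1$, so both sides go to zero.

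The left side of (D7) for $I=S$ also goes to zero. The right side does not, because the map $f_0\otimes\dots\otimes f_d\mapsto f_0\pa_{s_1}(f_1\pa_{s_2}(\cdots\pa_{s_d}(f_d)))$ sends $\F(z_{\uw})(1^\otimes)$ to $(-1)^d$. So (D7) does not follow from the other relations.
\end{proof}

\section{Proofs}

\subsection{$\F$ is a functor}\label{subsec-functor}

The images of the generators are admissible. For $\delta$ this is the second formula in \eqref{galois}, and for the others it is immediate. Relations (D1)--(D5) follow directly from the definition of a Frobenius realization, as in~\cite{ESW}.

Consider (D6), and extend scalars to $Q$. The paths for $Z$ are the walks of length $m-1$ from a fixed vertex of the $2m$-gon formed by the cosets of $\langle s\rangle$ and $\langle t\rangle$ in $W_I$. We record them as sequences of signs. A cap kills the walks that read $++$ or $--$ at its position. It sends those reading $+-$ or $-+$ to nonzero multiples of the shortened walk. Hence a vector killed by all caps is determined by its coefficients on the $m$ walks $+\dots+-\dots-$.

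All caps kill $1^\otimes$, so they kill the image of $\F(\iota_Z)$. This image has dimension $m$ by \eqref{split}. It is therefore the common kernel of the caps, and it contains the image of $\F(\JW)$. It follows that $\F(\iota_Z\pi_Z\JW)=u\F(\JW)$.

On the other hand, $\F(\pi_Z)$ kills every cup. Indeed, for $g\in R^s$ and dual families for $R^t\subset R$ we have $\sum\pa_s(a_i\pa_t(b_ig))=\pa_sg=0$. So $\F(\pi_Z\JW)=\F(\pi_Z)$, and (D6) follows.

For (D7), the map $\F(z_{\uw})$ acts diagonally on paths. It vanishes on all of them except the unique path ending at $w_I$, so it factors through $\pr_{\uw}$. Finally $\pr_{\uw}\circ\F(\iota_{B_{\uw}}\pi_{B_{\uw}})=u_{\uw}\pr_{\uw}$, since both sides agree on $1^\otimes$ by \eqref{split}. \qed

\subsection{Liftings}\label{subsec-lift}

Fix a calculus satisfying (V). Let $\Omega\subset W$ be a nonempty lower set. Let $\HH^I_\Omega$ be the category of objects supported on cosets that meet $\Omega$. These categories are preserved by $\Res$.

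\begin{defn}
A \emph{lifting} over $\Omega$ consists of $R$-linear functors $G\colon\HH^I_\Omega\to\M^I$ for all $I$, and natural isomorphisms $\gamma^J_I\colon G\Res^J_I\to\Res^J_IG$ for all $J\subset I$. We require that $G(R)=[\mt]$, that $G(f)=f$ for boxes $f$ in the rightmost region, and that $\gamma$ be transitive: $\gamma^J_I=\Res^K_I(\gamma^J_K)\circ\gamma^K_I$ for $J\subset K\subset I$.
\end{defn}

Suppose $N\in\HH^I_\Omega$ and $\Ind^J_IN\in\HH^J_\Omega$. By adjunction, there are unique maps $c\colon\Ind GN\to G\Ind N$ and $c'\colon G\Ind N\to\Ind GN$ with
\[ \Res(c)\,\eta=\gamma\,G(\eta),\qquad\tau\Res(c')=G(\tau)\,\gamma^{-1}. \]
They are natural in $N$. They are also transitive, because $\gamma$, $\eta$ and $\tau$ are: for $J\subset K\subset I$ we have $c^J_I=c^J_K\circ\Ind^J_K(c^K_I)$, and dually for $c'$. For $f\colon X\to\Ind N$ and $g\colon\Ind N\to Y$ we write
\[ f^\flat=\tau\Res(f)\colon\Res X\to N,\qquad g^\sharp=\Res(g)\,\eta\colon N\to\Res Y. \]
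When $X,Y\in\HH^J_\Omega$, naturality of $\gamma$ gives
\begin{equation}\label{mates}
(c'\,Gf)^\flat=G(f^\flat)\,\gamma^{-1},\qquad (Gg\;c)^\sharp=\gamma\,G(g^\sharp).
\end{equation}

\begin{lemma}\label{cc}
We have $c'c=1$ and $\Res(cc')=1$. Thus $c$ is split injective, and its cokernel $C^J_I(N)\in\M^J$ is killed by $\Res^J_I$.
\end{lemma}

\begin{proof}
Boxes are natural and are preserved by $G$. So for $f\in R^J$,
\[ \tau\Res(f)\Res(c'c)\,\eta=G(\tau)\,\gamma^{-1}\Res(f)\,\gamma\,G(\eta)=G(\tau\Res(f)\eta)=\tau\Res(f)\,\eta. \]
The maps $\tau\Res(f)$ are jointly monic, so $\Res(c'c)\eta=\eta$, and $c'c=1$ by adjunction. Inserting the second identity of \eqref{frames} between $\Res c$ and $\Res c'$ gives
\[ \Res(cc')=\gamma\,G\bigl(\textstyle\sum\Res(a_i)\eta\tau\Res(b_i)\bigr)\,\gamma^{-1}=1.\qedhere \]
\end{proof}

Fix $X\in\HH^I_\Omega$. A word $Z$ starting at $I$ is \emph{in range} if $XZ_0$ lies in $\HH_\Omega$ for each initial segment $Z_0$ of $Z$. Define $\theta_Z\colon G(X)Z\to G(XZ)$ by applying $\gamma^{-1}$ at ascending steps and $c$ at descending steps. Define $\theta'_Z$ in the opposite direction using $\gamma$ and $c'$. Then $\theta'_Z\theta_Z=1$.

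\begin{lemma}\label{theta}
Let $\phi\colon Z\to Z'$ be a composite of generators, through words in range. If only boxes, crossings, $\eta$ and $\eps$ occur, then $G(X\phi)\,\theta_Z=\theta_{Z'}\,(G(X)\phi)$. If only boxes, crossings, $\tau$ and $\delta$ occur, then $\theta'_{Z'}\,G(X\phi)=(G(X)\phi)\,\theta'_Z$. If $\theta$ is invertible for all the words that occur, then both formulas hold for any $\phi$.
\end{lemma}

\begin{proof}
By naturality it is enough to treat a single generator with no strands beside it. Boxes are preserved by $G$. For crossings the formulas are the transitivity of $\gamma$, and for $\eta$ and $\tau$ they are the definitions of $c$ and $c'$. For $\eps$ and $\delta$ they are \eqref{mates}, with $g=\eps$ and $f=\delta$. When the maps $\theta$ are invertible, the two formulas are equivalent.
\end{proof}

A lifting is \emph{good} if $c^J_I$ is invertible on $N\in\HH^I$ whenever $\Ind_IN\in\HH^\mt_\Omega$. The last condition says that every coset in the support of $N$ is contained in $\Omega$.

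\begin{prop}\label{step}
Let $x\ne e$ be a maximal element of a finite lower set $\Omega$, and let $\Omega'=\Omega\smallsetminus\{x\}$. Every good lifting over $\Omega'$ extends to a good lifting over $\Omega$.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{criterion}, assuming Proposition~\ref{step}]
The category $\HH^I_{\{e\}}$ is generated by $\Res_IR$, whose endomorphism ring is $R$. Setting $G(\Res_IR)=[\mt,I]$ and $\gamma=1$ gives a good lifting over $\{e\}$. Adding the elements of $W$ in order of length, we obtain a lifting over $W$ in which every $c$ is invertible. Apply Lemma~\ref{theta} with $X=R$. Any $\phi\colon Z\to Z'$ between words beginning with $\mt$ satisfies $\phi=\theta_{Z'}^{-1}\,G(\F\phi)\,\theta_Z$. So $\F\phi=0$ implies $\phi=0$.
\end{proof}

\subsection{The inductive step}\label{subsec-step}

We now prove Proposition~\ref{step}. Let $L=\{s\in S: xs<x\}$, a nonempty finitary set. Two facts are used throughout. The coset $xW_I$ is contained in $\Omega$ exactly when $I\subset L$. The categories $\HH^I_\Omega$ and $\HH^I_{\Omega'}$ differ exactly when $I\cap L=\mt$.

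\medskip
\noindent\textbf{Step 1.} \emph{Let $\mt\ne J\subsetneq I\subset L$, and let $N\in\HH^I$ satisfy $\Ind_IN\in\HH^\mt_\Omega$. Then $c^J_I$ is invertible on $N$.}

The statement concerns the given lifting over $\Omega'$, because a coset contained in $\Omega$ with at least two elements meets $\Omega'$. We induct on $|I|$.

Suppose $|I|=2$ and $J=\{r\}$. By Proposition~\ref{cells}(b) and goodness, we may assume $N=B_p$ with $p=xW_I$. Put $y=p_-$, so that $x=yw_I$. Name the elements $s,t$ of $I$ so that the word $Z=[s,\mt,t,\dots]$ of (D6) ends in $r$. Let $X=\Res_sB_y$, so that $N=X[s,I]$.

Consider the words that occur in $\JW$, writing each matching as caps followed by cups. At each descending step of such a word, we induce to an object of the form $B_y$ followed by fewer than $m_{st}$ factors $B_s,B_t$. This object lies in $\HH^\mt_{\Omega'}$. So these words are in range over $\Omega'$, and their maps $\theta$ are invertible by goodness.

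The words that occur in $\iota_Z$ and $\pi_Z$ have the form $Z_0[K,I,r]$, where $Z_0$ is an initial segment of $Z$ ending in $K$. They are also in range, because $XZ_0[K,I]$ is supported on cosets $q\le p$, and these are contained in $\Omega$. Put $\vartheta=\theta_{[s,I,r]}$ and $\vartheta'=\theta'_{[s,I,r]}$. Lemma~\ref{theta} and (D6) give
\begin{align*}
G(X\iota_Z)\,\vartheta\vartheta'\,G(X\pi_Z)&=\theta_Z\,\bigl(G(X)\,\iota_Z\pi_Z\bigr)\,\theta'_Z=u\,\theta_Z\,\bigl(G(X)\,\JW\bigr)\,\theta'_Z\\
&=u\,G(X\,\JW)=G(X\iota_Z)\,G(X\pi_Z).
\end{align*}
By \eqref{split}, $G(X\pi_Z)G(X\iota_Z)=u$. Hence $\vartheta\vartheta'=1$, which says that $cc'=1$ on $N$.

Now suppose $|I|\ge3$. For $\mt\neq J\subset K\subsetneq I$, the map $c^J_K$ is invertible on $\Ind^K_IN$ by induction. Transitivity gives $C^J_I(N)\cong\Ind^J_KC^K_I(N)$. The poset of nonempty proper subsets of $I$ is connected, so
\[ Y=\Ind_JC^J_I(N) \]
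is independent of $J$ up to isomorphism. Thus $Y$ is induced from every proper subset of $I$. Moreover, $\Res_IY$ is a retract of a sum of copies of $\Res^J_IC^J_I(N)=0$. By (V) we have $Y=0$. So $C^J_I(N)$, being a retract of $\Res_JY$, is zero.

\medskip
\noindent\textbf{Step 2.} \emph{The functor $G$ extends to $\HH^\mt_\Omega$.}

Let $N=B_{xW_L}\in\HH^L_{\Omega'}$, and put
\[ P=\Ind_LN,\qquad\tilde P=\Ind_LGN,\qquad N_K=\Ind^K_LN\quad(\mt\ne K\subset L). \]
Then $P\in\HH^\mt_\Omega$ and $\dim P_x=1$. By Step 1 we may identify $GN_K$ with $\Ind^K_LGN$ by means of $c$. Then $P=\Ind_KN_K$ and $\tilde P=\Ind_KGN_K$, and each map $c\colon \Ind^K_{K'}GN_{K'}\to GN_K$ becomes the identity.

Let $f\colon X\to P$ and $g\colon P\to Y$ with $X,Y\in\HH^\mt_{\Omega'}$. Using the adjunctions for $\mt\subset K$, define $Gf\colon GX\to\tilde P$ and $Gg\colon\tilde P\to GY$ by
\begin{equation}\label{defG}
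(Gf)^\flat=G(f^\flat)\,\gamma^{-1},\qquad(Gg)^\sharp=\gamma\,G(g^\sharp).
\end{equation}
These maps are natural in $X$ and $Y$. They do not depend on $K$, by \eqref{mates} for $K\subset L$ and transitivity. To apply Corollary~\ref{extend} we must show that $Gg\circ Gf=G(gf)$.

Take $K=\{s\}$. For $\phi\colon\Res_sX\to\Res_sY$, put $\tr\phi=\eps\Ind(\phi)\,\delta\colon X\to Y$. With $\phi=g^\sharp f^\flat$ we have $gf=\tr\phi$ and $Gg\circ Gf=\tr(\gamma\,G(\phi)\,\gamma^{-1})$. It therefore suffices to prove
\begin{equation}\label{transfer}
G(\tr\phi)=\tr(\gamma\,G(\phi)\,\gamma^{-1})\qquad\text{for every }\phi\colon\Res_sX\to\Res_sY.
\end{equation}
By Proposition~\ref{cells}(a) we may assume that $\phi=\sigma'(e')\sigma(e)$ factors through $B_q$, where $q=\{y,ys\}$, $y<ys$ and $y\in\Omega'$. We are free to choose the sections. There are two cases.

If $ys\in\Omega'$, then $\Ind_sB_q\in\HH^\mt_{\Omega'}$. Write $\phi=g_1^\sharp f_1^\flat$, with $f_1\colon X\to\Ind_sB_q$ and $g_1\colon\Ind_sB_q\to Y$. The left side of \eqref{transfer} is $G(g_1f_1)$. By \eqref{mates} the right side is $Gg_1\circ cc'\circ Gf_1$. They agree because the lifting over $\Omega'$ is good.

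If $ys\notin\Omega'$, then $X_{ys}=Y_{ys}=0$. A morphism $\Res_sX\to T_q$ then factors through $X_y$, so it is automatically a morphism $X\to T_y$. Thus $E_q(\Res_sX)=E_y(X)$, and likewise $E'_q(\Res_sY)=E'_y(Y)$. We may therefore choose the sections so that $\phi=\Res_s(h)$ for some $h\colon X\to Y$. By (D4), both sides of \eqref{transfer} are $G(h)$ composed with the box $\alpha_s$.

So $G$ extends to $\HH^\mt_\Omega$, with $GP=\tilde P$.

\medskip
\noindent\textbf{Step 3.} \emph{For $I\cap L\neq\mt$, the isomorphism $\gamma_I=\gamma^\mt_I$ extends to $\HH^\mt_\Omega$, and $G$ preserves boxes on $\HH^\mt_\Omega$.}

For $\mt\ne K\subset L$, define $\gamma_K\colon G\Res_K\Ind_KN_K\to\Res_K\Ind_KGN_K$ by
\[ \gamma_K=\textstyle\sum_i\Res(a_i)\,\eta\circ G(\tau\Res(b_i)). \]
Use \eqref{frames} and the fact that $G$ preserves boxes on $\HH^K_{\Omega'}$. We find that $\gamma_K$ has inverse $\sum G(\Res(a_i)\eta)\circ\tau\Res(b_i)$, and that for $h\in R$
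\begin{equation}\label{defgamma}
\gamma_K\,G(\Res(h)\eta)=\Res(h)\eta,\qquad\tau\Res(h)\,\gamma_K=G(\tau\Res(h)).
\end{equation}
The first identity characterizes $\gamma_K$. It also gives $\gamma_KG(\Res h)=\Res(h)\gamma_K$.

We check naturality. For $g\colon P\to Y$ as in Step 2, precompose $\gamma_KG(\Res g)$ and $\Res(Gg)\gamma_K$ with $G(\Res(h)\eta)$. By \eqref{defG} and \eqref{defgamma}, both become $\Res(h)\,\gamma_K\,G(g^\sharp)$. So they are equal. For $f\colon X\to P$, postcompose $\gamma_KG(\Res f)$ and $\Res(Gf)\gamma_K$ with $\tau\Res(h)$. Both become $G(f^\flat\Res(h))$, so they are equal. By Corollary~\ref{extend}, $\gamma_K$ is natural on $\HH^\mt_\Omega$.

Let $\mt\neq K\subset K'\subset L$. We have $\eta^\mt_{K'}=\Res^K_{K'}(\eta^\mt_K)\,\eta^K_{K'}$, and our identifications give $\gamma^K_{K'}G(\eta^K_{K'})=\eta^K_{K'}$ on $N_{K'}$. Hence
\[ \Res(\gamma_K)\,\gamma^K_{K'}\,G\bigl(\Res(h)\eta^\mt_{K'}\bigr)=\Res\bigl(\gamma_K\,G(\Res(h)\eta^\mt_K)\bigr)\,\gamma^K_{K'}\,G(\eta^K_{K'})=\Res(h)\eta^\mt_{K'}. \]
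By the characterization, $\Res(\gamma_K)\gamma^K_{K'}=\gamma_{K'}$ at $P$.

For any $I$ that meets $L$, we can now put $\gamma_I=\Res(\gamma_K)\gamma^K_I$, where $K$ is any nonempty subset of $I\cap L$. The result equals the one for $K=I\cap L$, so it does not depend on $K$. It is natural, and transitivity holds for $\mt\subset J\subset I$ whenever $J$ meets $L$.

Finally, let $h\in R$ be a box on $P$, and let $s\in L$. We have
\[ \Res_s(Gh)=\gamma_s\,G(\Res_sh)\,\gamma_s^{-1}=\Res_s(h). \]
Since $\tilde P$ is induced from $s$, this gives $Gh=h$ on $\tilde P$. By naturality, $G$ preserves boxes on all of $\HH^\mt_\Omega$.

\medskip
\noindent\textbf{Step 4.} \emph{The lifting extends to $\HH^J_\Omega$ for $J\neq\mt$ disjoint from $L$.}

Here $x$ is minimal in $p=xW_J$. The object $\Res_JP$ lies in $\HH^J_\Omega$, and its component at $p$ is a line. We put $G\Res_JP=\Res_J\tilde P$.

If $N'\in\HH^J_{\Omega'}$, then $(\Ind_JN')_x=0$. So adjunction and Proposition~\ref{cells}(a),(b) give
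\[ \Hom(N',\Res_JP)=\Hom(\Ind_JN',P)=\Hom(-,P)\otimes_{\HH^\mt_{\Omega'}}\Hom(N',\Res_J-), \]
and dually for maps out of $\Res_JP$. Let $f,g$ be as in Step 2, and let $\phi\colon N'\to\Res X$ and $\psi\colon\Res Y\to N''$ be morphisms in $\HH^J_{\Omega'}$. We may then define
\[ G(\Res(f)\phi)=\Res(Gf)\,\gamma\,G(\phi),\qquad G(\psi\Res(g))=G(\psi)\,\gamma^{-1}\Res(Gg). \]
These are well defined because $\gamma$ is natural on $\HH^\mt_{\Omega'}$. By Step 2 their composite is
\[ G(\psi)\,\gamma^{-1}\Res(G(gf))\,\gamma\,G(\phi)=G(\psi\Res(gf)\phi). \]
So Corollary~\ref{extend} extends $G$ to $\HH^J_\Omega$. By construction, setting $\gamma_J=1$ at $P$ extends $\gamma_J$ naturally to $\HH^\mt_\Omega$. A box on $\Res_JP$ is the restriction of a box on $P$, so $G$ preserves boxes.

At this point $\gamma_I$ is defined on $\HH^\mt_\Omega$ for every $I$. For $J\subset I$, with $J$ as above, let the value of $\gamma^J_I$ at $\Res_JP$ be the value of $\gamma_I$ at $P$. This commutes with the maps $\Res_J(f)$ and $\Res_J(g)$. Indeed, $\gamma_I$ and $\gamma_J$ are natural, and $\gamma_I=\Res(\gamma_J)\gamma^J_I$ on $P$ and on $\HH^\mt_{\Omega'}$. These maps, composed with morphisms of $\HH^J_{\Omega'}$, span all morphisms between $\Res_JP$ and $\HH^J_{\Omega'}$. So $\gamma^J_I$ extends naturally.

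It remains to check transitivity for $J\subset K\subset I$ at the new generator $\Res_JP$, where now $J=\mt$ is allowed. This is the identity $\gamma_I=\Res(\gamma_K)\gamma^K_I$ at $P$. It holds by Step 3 if $K$ meets $L$, and by definition otherwise. We have constructed a lifting over $\Omega$.

\medskip
\noindent\textbf{Step 5.} \emph{The new lifting is good.}

Let $J\subsetneq I$, and let $N'\in\HH^I$ satisfy $\Ind_IN'\in\HH^\mt_\Omega$. If $xW_I$ is not in the support of $N'$, then $c$ is invertible by goodness over $\Omega'$. Otherwise $I\subset L$, and Step 1 covers the case $J\ne\mt$.

For $J=\mt$, apply Proposition~\ref{cells}(c) to the lower set of cosets contained in $\Omega$. It shows that we need only treat $N'=N_I$. There $\Res(c)\eta=\gamma_IG(\eta)=\eta$ by \eqref{defgamma}, so $c$ is the identity of $\tilde P$. This proves Proposition~\ref{step}, and with it Proposition~\ref{criterion} and Theorem~\ref{main}. \qed

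\subsection{Torsion primes}\label{subsec-torsion}

We prove Lemma~\ref{torsion}. Let $\kappa$ be the residue field, and suppose that $I$ has one of the excluded types. The vanishing of the quantum binomial coefficients has the following effect on the Cartan matrix. For $m_{st}=2$ the two entries vanish. For $m_{st}=3,4,5$ their product is $1$, $2$, $\varphi^2$ respectively, where $\varphi^2=\varphi+1$. In the cases at hand these products are nonzero in $\kappa$. The Coxeter graph is a tree, so after rescaling the roots, the Cartan matrix over $\kappa$ is the reduction of the standard one over $\Z$ or $\Z[\varphi]$.

Let $\Lambda$ be the standard weight lattice, tensored with $\kappa$. Sending $v$ to the weight with coordinates $(\alpha_s^\vee(v))_{s\in I}$ defines a ring homomorphism $R\to\operatorname{Sym}\Lambda$. It commutes with the operators $\pa_s$ up to the rescaling, since they are twisted derivations determined by their values on linear forms. As $\pa_I$ is onto, the Demazure operator of $w_I$ takes the value $1$ on some $f\in\operatorname{Sym}\Lambda$.

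For a Weyl group, this says that $p$ does not divide the torsion index of the simply connected root datum. By~\cite{De}, the primes dividing that index are $2$ in type $D_n$, $n\geq4$; $2,3$ in types $E_6,E_7,F_4$; and $2,3,5$ in type $E_8$. This is a contradiction.

In types $H_3$ and $H_4$, the equation for $f$ says that the product of the positive roots equals $\pm\sum_{y\in W_I}\operatorname{sgn}(y)\,y(f)$. Let $g\in W_I$ have order $p$. Modulo the prime ideal generated by $(g-1)\Lambda$, the element $g$ acts trivially, so the sum over each coset $\langle g\rangle y$ vanishes. Hence some root lies in $(g-1)\Lambda$.

For $p=2$ it is enough to treat $H_3$, which is contained in $H_4$. Take $g=-1$. Then $(g-1)\Lambda=0$. But no root vanishes in $\Lambda$, since every simple root has a coordinate $-1$ or $-\varphi$.

For $H_4$ the Cartan determinant is a unit of $\Z[\varphi]$. So $\Lambda$ is the reduction of the root lattice, and carries a form for which $\langle\alpha,\alpha\rangle=2$ on roots. Identify the roots with the elements of the binary icosahedral group, and let $g$ be left multiplication by an element of order $p\in\{3,5\}$. Then $g+g^{-1}$ is the scalar $2\cos(2\pi/p)$ or its conjugate, which equals $2$ in $\kappa$. It follows that $\langle(g-1)v,(g-1)v\rangle=0$ for all $v\in\Lambda$. So $(g-1)\Lambda$ contains no root. This contradiction proves the lemma, and completes the proof of Theorem~\ref{second}. \qed

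\begin{thebibliography}{EKLP2}

\bibitem[Ab1]{Ab1} N.~Abe, \emph{A bimodule description of the Hecke category}, Compos. Math. 157 (2021); arXiv:1901.02336.

\bibitem[Ab2]{Ab2} N.~Abe, \emph{Singular Soergel bimodules for realizations}, arXiv:2401.04994.

\bibitem[De]{De} M.~Demazure, \emph{Invariants sym\'etriques entiers des groupes de Weyl et torsion}, Invent. Math. 21 (1973), 287--301.

\bibitem[E1]{E1} B.~Elias, \emph{The two-color Soergel calculus}, arXiv:1308.6611.

\bibitem[E2]{E2} B.~Elias, \emph{Quantum Satake in type A: part I}, arXiv:1403.5570.

\bibitem[EK]{EK} B.~Elias and M.~Khovanov, \emph{Diagrammatics for Soergel categories}, arXiv:0902.4700.

\bibitem[EKLP1]{EKLP1} B.~Elias, H.~Ko, N.~Libedinsky and L.~Patimo, \emph{Demazure operators for double cosets}, arXiv:2307.15021.

\bibitem[EKLP2]{EKLP2} B.~Elias, H.~Ko, N.~Libedinsky and L.~Patimo, \emph{Singular light leaves}, arXiv:2401.03053.

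\bibitem[ELi]{ELi} B.~Elias and N.~Libedinsky, \emph{Indecomposable Soergel bimodules for universal Coxeter groups}, Trans. Amer. Math. Soc. 369 (2017).

\bibitem[ELo]{ELo} B.~Elias and I.~Losev, \emph{Modular representation theory in type A via Soergel bimodules}, arXiv:1701.00560.

\bibitem[ESW]{ESW} B.~Elias, N.~Snyder and G.~Williamson, \emph{On cubes of Frobenius extensions}, arXiv:1308.5994.

\bibitem[ET]{ET} B.~Elias and K.~P.~Thomas, \emph{Quantum Satake in type A: the general and generic case}, arXiv:2609.23253.

\bibitem[EW]{EW} B.~Elias and G.~Williamson, \emph{Soergel calculus}, arXiv:1309.0865.

\bibitem[EW2]{EW2} B.~Elias and G.~Williamson, \emph{Localized calculus for the Hecke category}, arXiv:2011.05432.

\bibitem[Ha]{Ha} A.~Hazi, \emph{Existence and rotatability of the two-colored Jones--Wenzl projector}, arXiv:2302.14476.

\bibitem[HRW]{HRW} M.~Hogancamp, D.~E.~V.~Rose and P.~Wedrich, \emph{A skein relation for singular Soergel bimodules}, arXiv:2107.08117.

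\bibitem[Li]{Li} N.~Libedinsky, \emph{Sur la cat\'egorie des bimodules de Soergel}, J. Algebra 320 (2008).

\bibitem[Ne]{Ne} L.~Nechitailo, \emph{Explicit $H_3$ relation in the diagrammatic Hecke category}, arXiv:2609.34053.

\bibitem[QR]{QR} H.~Queffelec and D.~E.~V.~Rose, \emph{The $\mathfrak{sl}_n$ foam 2-category: a combinatorial formulation of Khovanov--Rozansky homology via categorical skew Howe duality}, Adv. Math. 302 (2016).

\bibitem[Sa]{Sa} C.~Sandvik, \emph{Calculating double-leaf coefficients in the Hecke category}, arXiv:2610.05299.

\bibitem[So]{So} W.~Soergel, \emph{Kazhdan--Lusztig-Polynome und unzerlegbare Bimoduln \"uber Polynomringen}, J. Inst. Math. Jussieu 6 (2007).

\bibitem[TT]{TT} J.~Tao and R.~Travkin, \emph{The affine Hecke category is a monoidal colimit}, preprint (2020).

\bibitem[We]{We} B.~Webster, \emph{Comparison of canonical bases for Schur and universal enveloping algebras}, Transform. Groups 22 (2017).

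\bibitem[Wi]{Wi} G.~Williamson, \emph{Singular Soergel bimodules}, arXiv:1010.1283.

\end{thebibliography}

\end{document}
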